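# Internal Waves and the Local Rigidity of Ellipses in Every Frequency Band

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectrum of internal gravity waves in a planar container. For an ellipse this spectrum is known to be pure point. We prove a local converse that uses only an arbitrarily narrow band of frequencies. Given an ellipse and a band, every sufficiently close smooth domain either is an ellipse or has an interval of absolutely continuous spectrum inside the band. No eccentricity or tilt is excluded. The proof rescales a hypothetical sequence of counterexamples to a pair of formal curves, uses Galois conjugation to spread information beyond the band, and concludes with a rationality criterion over a function field.

## 1. Introduction

Internal waves are small oscillations of a stably stratified fluid. Their frequency fixes the slope at which they travel, so a ray in a planar container alternates between two directions. The induced map of the boundary is the *chess billiard*, which goes back to John (1941). When it has hyperbolic periodic orbits, waves focus on the attractors described by Maas and Lam (1995).

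These dynamics govern a self-adjoint operator studied by Aleksandryan (1960) and Ralston (1973). Its spectrum is always $[0,1]$, but its spectral type depends on the container. Dyatlov, Wang and Zworski (2025) proved that hyperbolic attractors produce absolutely continuous spectrum. For an ellipse the spectrum is pure point; see Colin de Verdière and Li (2023). The corresponding inverse problem asks whether the absence of attractors identifies the ellipse.

We solve this problem near every ellipse, assuming only that attractors are absent from *some* band. A narrow band contains no periodic orbits of small period, and the low Fourier modes of the boundary are then invisible to first order. As the band shrinks, the order at which these modes can be detected grows without bound. We therefore need an argument that treats all orders together.

There are three steps:

1. From a sequence of counterexamples, extract two formal curves whose chess billiard has finite order at every resonance in an arc.
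2. Show that the same property holds at all but finitely many resonances.
3. Show that this forces one of the curves to be a line, which the construction excludes.

Section 2 states the result and introduces coordinates. Sections 3, 4 and 5 carry out the three steps. Section 6 discusses related work. The proofs are collected in the appendix.

## 2. Internal waves and chess billiards

Let $\Omega\subset\mathbb R^2$ be a bounded convex domain with smooth boundary of positive curvature. Give $H^1_0(\Omega)$ the Dirichlet inner product and define $P$ by
$$\int_\Omega\nabla Pu\cdot\nabla v=\int_\Omega\partial_{x_2}u\,\partial_{x_2}v\qquad\text{for all }v\in H^1_0(\Omega).$$
This operator is unitarily equivalent to $\partial_{x_2}^2\Delta_\Omega^{-1}$ on $H^{-1}(\Omega)$. Our main result is the following.

**Proposition 2.1.** *Let $\mathcal E$ be an ellipse and $I\subset(0,1)$ a nonempty open interval. There are $r\in\mathbb N$ and $\eta>0$ with this property. If $\partial\Omega$ is smooth and $\eta$-close to $\partial\mathcal E$ in $C^r$, and $\Omega$ is not an ellipse, then $P$ has purely absolutely continuous spectrum filling a nonempty open subinterval of $I$.*

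Thus a domain in this neighborhood is an ellipse as soon as its spectrum in $I$ is pure point, or its eigenvalues are dense in $I$.

### 2.1. Closure

For $0<\lambda<1$, let $\gamma^\pm$ exchange the boundary points on each level line of $\pm x_1/\lambda+x_2/\sqrt{1-\lambda^2}$. The chess billiard map is $b=\gamma^+\circ\gamma^-$. Call $\lambda$ *Morse–Smale* if $b$ has periodic points and all of them are hyperbolic.

We use three facts from Dyatlov, Wang and Zworski (2025, Theorem 2 and Section 2.2):

- The lift of $b$ satisfies $\partial_\lambda b>0$.
- The Morse–Smale values form an open set.
- If $\lambda$ is Morse–Smale, the spectrum of $P$ is purely absolutely continuous near $\lambda^2$.

We also use $\sigma(P)=[0,1]$ (Ralston, 1973).

**Condition 2.1** (closure). *Whenever $\lambda^2\in I$ and $b^q$ has a fixed point, $b^q$ is the identity.*

**Claim 2.1.** *If Condition 2.1 fails, then $\lambda^2\in I$ for some Morse–Smale value $\lambda$.*

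If Proposition 2.1 were false, there would consequently be non-elliptic domains $\Omega_\nu\to\mathcal E$ in $C^\infty$ satisfying Condition 2.1. We fix such a sequence and usually suppress $\nu$.

### 2.2. Conformal coordinates

**Claim 2.2.** *After a convergent sequence of affine changes of variable with invertible limit, $\partial\Omega_\nu$ is parametrized by*
$$z(\zeta)=\zeta+\sum_{k\ge1}\bar a_k\zeta^{-k-1},\qquad|\zeta|=1,$$
*where $a=(a_k)\ne0$ and $\sum k^s|a_k|\to0$ for every $s$.*

Put $\|a\|=\sum k^2|a_k|$. Label the direction of the level lines of $z+\beta\bar z$ by $\beta=e^{i\theta}$. The two directions belonging to a frequency are exchanged by a projective involution, which fixes the original horizontal and vertical directions. After a rotation making its fixed points complex conjugate, it is
$$\beta^*=\frac{\kappa\beta-1}{\beta-\kappa},\qquad-1<\kappa<1.$$
The parameter $\kappa=\kappa_\nu$ converges in $(-1,1)$. Define
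$$\mu(\beta)=\beta/\beta^*,\qquad e_n(\beta)=\beta^{n+1}\beta^*.$$
The function $\mu$ is a Blaschke product of degree two. We call $\beta$ a *resonance of order $q$* if $\mu(\beta)$ is a root of unity of order $q$.

Let $S_k(x,y)=\sum_{j=0}^kx^jy^{k-j}$ and $F=\sum a_kS_k(\zeta,\zeta')$. Dividing the chord equation by $\zeta-\zeta'$ shows that the endpoints of a chord in direction $\beta$ satisfy
$$\zeta\zeta'=\frac{\beta+\bar F}{1+\beta F}.\tag{2.1}$$
Write $\zeta'=\gamma_\beta(\zeta)$, so that $b=\gamma_\beta\circ\gamma_{\beta^*}$. When $a=0$, this is multiplication by $\mu$.

Finally, fix a closed arc $J$ of positive length such that, for large $\nu$, closure holds on a fixed neighborhood of $J$ and $|\beta-\beta^*|$ is bounded below on $J$.

## 3. Scaling

### 3.1. The limit map

For formal series $f=\sum_{k\ge1}\alpha_k\zeta^{k+1}$ and $g=\sum_{k\ge1}\alpha'_k\zeta^{k+1}$, set
$$A_\beta=\zeta+\beta f,\qquad B_\beta=\beta\zeta+g,\qquad\Gamma_\beta=B_\beta^{-1}\circ A_\beta,\qquad T_\beta=\Gamma_\beta^{-1}\circ\Gamma_{\beta^*}.$$
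Then $T_\beta=\mu\zeta+\cdots$ is the chess billiard between the formal curves $w=f(z)$ and $z=g(w)$.

**Definition 3.1.** The pair $(f,g)$ *closes to order $k$* at a resonance $\beta$ of order $q$ if $T_\beta^q\equiv\zeta\pmod{\zeta^{k+2}}$. It *closes* at $\beta$ if this holds for every $k$.

Closing to order $k$ involves only coefficients with index at most $k$. The next lemma shows how $T_\beta$ arises from $b$.

**Lemma 3.1.** *Fix $N$. Suppose $a_k=\varepsilon^k\alpha_k$ for $k\le N$, with $\alpha$ in a bounded set, and $a_k=0$ otherwise. Put $\alpha'_k=\bar\alpha_k$. There is $c>0$ such that, for every $q$ and $\varepsilon<c/q$,*
$$b^q(\zeta)=\mu^q\zeta\,e^{E_q(\varepsilon\zeta,\,\varepsilon/\zeta)},\qquad T_\beta^q(X)=\mu^qX\,e^{E_q(X,0)}.$$
*Here $E_q$ is holomorphic and bounded by one on the bidisc of radius $c/q$. It vanishes at the origin and depends continuously on $(\alpha,\beta,\beta^*)$.*

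### 3.2. Passing to the limit

Closure forces the scaling assumed in Lemma 3.1. Put $\varepsilon_N=\max_{k\le N}|a_k|^{1/k}$.

**Lemma 3.2.** *There is $N_0$ such that, for each $N\ge N_0$, as $\nu\to\infty$,*
$$\sum_{k>N}k^2|a_k|=O(\varepsilon_N^{N+1/2}),\qquad\varepsilon_{N+1}=O(\varepsilon_N).$$

**Proposition 3.1.** *For the limiting value of $\kappa$, there is a nonzero pair $(f,g)$ with $\alpha'_k=\bar\alpha_k$ that closes at every resonance in $J$.*

In Sections 4 and 5, $\kappa$ denotes this limiting value.

## 4. Conjugate resonances

An automorphism of $\mathbb C$ that fixes $\kappa$ and the coefficients of $(f,g)$ permutes the resonances at which the pair closes. To exploit this, we show that the coefficients lie in a finitely generated field.

The first ingredient is a uniqueness statement. Let $m$ be the least index with $\alpha_m\neq0$. Then also $\alpha'_m\ne0$.

**Lemma 4.1.** *Suppose a second pair has coefficients $\alpha_j+\delta_j$ and $\alpha'_j+\delta'_j$, where $\delta_j=\delta'_j=0$ for $j<n$ and $n>m$. Suppose $\beta\ne\beta^*$, $\mu(\beta)^k=1$, and both pairs close to order $k$ at $\beta$.*

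*(a) If $k=n$, then $\delta_n+\delta'_n/e_n(\beta)=0$.*

*(b) If $k=n+m$ and $\mu(\beta)^m\ne1$, then*
$$\delta_k-U_n(\beta)\delta_n+\frac{\delta'_k-U'_n(\beta)\delta'_n}{e_k(\beta)}=0,$$
*where*
$$U_n=(n-m)\varphi_m+(m+1)\alpha_m(\beta+\beta^*),$$
$$U'_n=(n-m)\psi_m+(m+1)\alpha'_m(1/\beta+1/\beta^*).$$
*The rational functions $\varphi_m,\psi_m$ of $\beta$ depend only on $\kappa,m,\alpha_m,\alpha'_m$.*

The second ingredient concerns roots of unity. The solutions of $\mu(\beta)=\omega$ are the roots of
$$\beta^2-\kappa(1+\omega)\beta+\omega,$$
whose discriminant is $D(\omega)=\kappa^2(1+\omega)^2-4\omega$. For a field $K\subset\mathbb C$, let $K^c$ be its extension by all roots of unity.

**Lemma 4.2.** *Let $K\ni\kappa$ be finitely generated over $\mathbb Q$, and let $\mathcal A$ be an arc of positive length.*

*(a) Every root of unity of sufficiently large order has a $K$-conjugate in $\mathcal A$.*

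*(b) Fix $C_0$. For large primes $p$, all but a bounded number of $c\in(\mathbb Z/p)^\times$ have the following property: at least $C_0$ primitive $p$-th roots $\omega$ satisfy $\omega,\omega^c\in\mathcal A$.*

*(c) Suppose $\kappa\ne0$ and fix integers $0<c_1<\dots<c_s$. Then $\prod_jD(\omega^{c_j})$ is a square in $K^c$ for only finitely many roots of unity $\omega$.*

Part (c) rests on the cyclotomic irreducibility theorem of Dvornicich and Zannier (2007). Together the two lemmas give:

**Proposition 4.1.** *The pair in Proposition 3.1 closes at all but finitely many resonances.*

## 5. Rigidity

We now regard $\beta$ as a variable. Over $\mathbb C(\beta)$ the map $T_\beta$ has an invariant formal vector field. Closure removes almost all poles of its coefficients, and the product formula then makes it rational. The dynamics at $\beta=0$, however, give it infinitely many zeros.

**Proposition 5.1.** *If $(f,g)$ closes at all but finitely many resonances, then $f=0$ or $g=0$.*

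Both series in Proposition 3.1 are nonzero. Propositions 4.1 and 5.1 therefore rule out the sequence $\Omega_\nu$, which proves Proposition 2.1.

## 6. Conclusions and related literature

Near an ellipse, any non-elliptic deformation creates attractors in a prescribed band of frequencies. The result is local. We make no assertion about domains far from ellipses, and our compactness argument gives no explicit values for $r$ and $\eta$.

The closest rigidity results concern ordinary billiards. Avila, De Simoi and Kaloshin (2016) and Kaloshin and Sorrentino (2018) proved local forms of Birkhoff's conjecture. Huang, Kaloshin and Sorrentino (2018) and Koval (2021) assume integrability only near the boundary, and OpenAI (2026) treats tables with a continuous collar of caustics. Those results concern a different reflection law and do not apply to $P$. From the local theory we borrow the strategy of bounding Fourier coefficients through periodic orbits and detecting low modes at higher order. Arithmetic of resonances also appears in Koval's work.

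The determinant argument for Proposition 5.1 is a function field version of the rationality criteria of Borel, Pólya and Dwork (1960). The convergence and zeros of the linearizing series follow the treatment of Lubin (1994). We include both arguments.

## Appendix: Proofs

**Proof of Claim 2.1.** Work with lifts, and choose integers $p,q$ so that $G(t,\lambda)=b^q(t)-t-2\pi p$ vanishes somewhere, but not everywhere, at $\lambda=\lambda_0$. Since $\partial_\lambda G>0$, the set $\{G=0\}$ is a smooth curve. Near a boundary point of the zero set of $G(\cdot,\lambda_0)$, it is the graph of a nonconstant function $\lambda(t)$.

Its projection thus contains intervals arbitrarily near $\lambda_0$. By Sard's theorem these contain a regular value of the projection. For that value, $G$ has zeros and $\partial_tG\ne0$ at each of them. These zeros are all the periodic points. ∎

**Proof of Claim 2.2.** Map $\mathcal E$ affinely to the unit disc, and then apply $z\mapsto z+\delta\bar z$ with $|\delta|\le1/2$. Write the exterior conformal map of the image of $\Omega_\nu$ as $c(\zeta+c_0+c_1/\zeta+\cdots)$ with $c>0$.

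For the image of $\mathcal E$, this map is $\zeta+\delta/\zeta$. Hence the continuous function $c_1(\delta)$ tends uniformly to $\delta$, and Brouwer's theorem supplies zeros $\delta_\nu\to0$. Translate and dilate to obtain $c_0=0$ and $c=1$. The Kellogg–Warschawski estimates give convergence in $C^\infty$. Finally, $a\ne0$ because $\Omega_\nu$ is not an ellipse. ∎

**Proof of Lemma 3.1.** Put $X=\varepsilon\zeta$, $Y=\varepsilon/\zeta$ and $\zeta'=\beta e^W/\zeta$. The corresponding variables for $\zeta'$ are $X'=\beta Ye^W$ and $Y'=Xe^{-W}/\beta$. Equation (2.1) becomes
$$e^W\Big(1+\beta\sum\alpha_kS_k(X,X')\Big)=1+\beta^{-1}\sum\bar\alpha_kS_k(Y,Y').$$
Treat $X,Y$ as independent. The implicit function theorem gives a holomorphic solution on a fixed bidisc, with $|W|\le C\rho$, where $\rho=\max(|X|,|Y|)$.

Each step multiplies $\rho$ by at most $e^{C\rho}$. Starting from $\rho<c/q$, we can therefore take $2q$ steps with $\sum|W|\le1$. The alternating sum of these values of $W$ is $E_q$.

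On $Y=0$ the equation reads $A_\beta(X)=B_\beta(Y')$. On $X=0$ it reads $A_\beta(X')=B_\beta(Y)$. This gives the formula for $T_\beta^q$. ∎

**Proof of Lemma 3.2.**

*Step 1: consecutive resonances.* Between consecutive solutions $\beta_1,\beta_2$ of $\mu^n=1$, the argument of $\beta$ increases by some $x$ and that of $\beta^*$ decreases by some $y$. Here $x+y=2\pi/n$, and $x/y$ is bounded above and away from zero. The argument of $e_n$ changes by $nx+O(1/n)$, which stays away from $2\pi\mathbb Z$.

Choose $N_0$ so that for $n>N_0$ every point of $J$ is within $C/n$ of such a pair in $J$, and
$$|e_n(\beta_1)-e_n(\beta_2)|\ge c.\tag{A.1}$$

*Step 2: the linear term.* Fix $N\ge N_0$. Split $a=a^\flat+a^\sharp$ into the indices $k\le N$ and $k>N$. Set
$$\varepsilon=\max\big(\varepsilon_N,\|a^\sharp\|^{1/(N+1/2)}\big),\qquad M=\lfloor\varepsilon^{-\vartheta}\rfloor,$$
with $\vartheta>0$ small. Then $0<\varepsilon\to0$ and $\|a\|=O(\varepsilon)$.

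For $\zeta=e^{it}$, equation (2.1) says $t'=\theta-t-2\arg(1+\beta F)$. Adding $a^\sharp$ to $a^\flat$ changes $t'$ by
$$\ell_\beta(t)+O(\varepsilon\|a^\sharp\|),\qquad\ell_\beta(t)=-2\operatorname{Im}\Big(\beta\sum_{k>N}a_kS_k(\zeta,\beta/\zeta)\Big).$$
The function $\ell_\beta(t)$ has Lipschitz constant $O(\|a^\sharp\|)$ in $(t,\theta)$ and satisfies $\ell_\beta(\theta-t)=\ell_\beta(t)$. For $n>N$, its $n$-th Fourier coefficient is
$$i\big(p_n(\beta)-\beta^{-n}\overline{p_n(\beta)}\big),\qquad p_n(\beta)=\sum_{l\ge0}a_{n+2l}\beta^{l+1}.$$

Let $N<n\le M$, and let $\beta\in J$ satisfy $\mu^n=1$. The lift of $b^n$ is $t+n\arg\mu+O(n\varepsilon)$. By the intermediate value theorem, $b^n$ has a fixed point at some parameter $\tilde\beta=\beta+O(\varepsilon)$. By closure it is the identity there.

Over $2n$ reflections, the orbits for $a$ and $a^\flat$ at $\tilde\beta$ stay within $O(n\|a^\sharp\|)$ of each other. They stay within $O(n\varepsilon)$ of the orbit for $a=0$ at $\beta$. The perturbation of each reflection has Lipschitz constant $O(\varepsilon)$. Summing the errors, with $s=\arg\mu(\beta)$, gives
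$$b_a^n(t)-b_{a^\flat}^n(t)=\sum_{j=0}^{n-1}\big[\ell_\beta(t+(j+1)s)-\ell_{\beta^*}(t+js)\big]+O(n^2\varepsilon\|a^\sharp\|).$$

The $n$-th Fourier coefficient of the sum is $in(\beta-\beta^*)(d_n+\bar d_n/e_n)$, where
$$d_n(\beta)=\sum_{l\ge0}a_{n+2l}S_l(\beta,\beta^*).$$
That of $b_a^n(t)-t$ is zero. That of $b_{a^\flat}^n(t)-t$ is $O((Cn\varepsilon)^n)$, by Lemma 3.1 and Cauchy's estimates. Hence
$$|d_n(\beta)+\overline{d_n(\beta)}/e_n(\beta)|\le C(n\varepsilon)^{N+1}.\tag{A.2}$$

*Step 3: inversion.* The generating function $\sum S_lX^l=[(1-\beta X)(1-\beta^*X)]^{-1}$ gives
$$a_n=d_n-(\beta+\beta^*)d_{n+2}+\beta\beta^*d_{n+4},\qquad\partial_\beta d_n=\sum_{j\ge0}\beta^jd_{n+2+2j},$$
and likewise for the partial derivative in $\beta^*$.

Let $Y_n=\sum_{k\ge n}\sup_J|d_k|$. The derivative of $d_n$ along $J$ is at most $CY_{n+1}$ in modulus. Apply (A.2) at the pair in (A.1) near any given point of $J$. This yields
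$$Y_n\le(1+C/n)Y_{n+1}+C(M\varepsilon)^{N+1},\qquad N<n\le M.$$
Claim 2.2 gives $Y_{M+1}=O_R(M^{-R})$ for every $R$. Iterating, and using the formula for $a_n$, we get
$$\|a^\sharp\|\le C_RM^{C'}\big(\varepsilon^{N+1}+M^{-R}\big),$$
where $C'$ does not depend on $\vartheta$ or $R$.

Choose $\vartheta$ small and then $R$ large, so that $\|a^\sharp\|=O(\varepsilon^{N+3/4})$. It follows that $\varepsilon=\varepsilon_N$ for large $\nu$. This proves the first assertion.

For $n=N+1$, the first assertion with $N+1$ in place of $N$ gives $d_n-a_n=o(\varepsilon_{N+1}^{N+1})$. By (A.1) and (A.2),
$$|a_{N+1}|\le C\varepsilon_N^{N+1}+o(\varepsilon_{N+1}^{N+1}),$$
which proves the second. ∎

**Proof of Proposition 3.1.** Put $\varepsilon=\varepsilon_{N_0}$. By Lemma 3.2, along a subsequence $a_k/\varepsilon^k\to\alpha_k$ for every $k$, and $\max_{k\le N_0}|\alpha_k|=1$.

Let $\beta\in J$ be a resonance of order $q$ for the limiting $\kappa$. As above, $b^q$ is the identity at parameters $\beta_\nu\to\beta$. Fix $n\geq1$ and truncate $a$ at $N\ge\max(n,N_0)$. This changes the lift of $b^q$ by $o(\varepsilon^n)$, so the $n$-th Fourier coefficient of $E_q(\varepsilon\zeta,\varepsilon/\zeta)$ is $o(\varepsilon^n)$.

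That coefficient equals $\varepsilon^n[X^n]E_q(X,0)+O(\varepsilon^{n+2})$. Thus $[X^n]E_q(X,0)$ vanishes in the limit. Since $n$ is arbitrary, $T_\beta^q$ is the identity. ∎

**Proof of Lemma 4.1.** Let $q$ be the order of $\beta$. For the first pair define
$$\varphi=\frac1q\sum_{j=0}^{q-1}\mu^{-j}T_\beta^j,\qquad\psi=\beta^{-1}\varphi\circ\Gamma_\beta^{-1}.$$
Modulo $\zeta^{k+2}$, the coordinates $\varphi,\psi$ turn $\Gamma_\beta$ and $\Gamma_{\beta^*}$ into division by $\beta$ and $\beta^*$.

Write $\delta f,\delta g$ for the differences between the pairs. Since $k<2n$, terms quadratic in these can be dropped. Varying $A_\beta(\zeta)=B_\beta(\xi)$ shows that the perturbed $\Gamma_\beta$ is $t\mapsto(t/\beta)(1+Z_\beta(t))$, where
$$Z_\beta(t)=\frac{\beta\,\delta f\,\varphi'}{\varphi A_\beta'}\Big|_{\varphi=t}-\frac{\delta g\,\psi'}{\psi B_\beta'}\Big|_{\psi=t/\beta}.$$
The perturbed $T_\beta$ is $\mu t(1+Z_{\beta^*}(t)-Z_\beta(\mu t))$. Since $\mu^k=1$, closure requires the coefficient of $t^k$ in the parentheses to vanish. Dividing by $\beta^*-\beta$ gives
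$$\operatorname{Res}\frac{\delta f\,\varphi'^2}{\varphi^{k+2}(1+\beta f')(1+\beta^*f')}+\frac1{e_k}\operatorname{Res}\frac{\delta g\,\psi'^2}{\psi^{k+2}(1+g'/\beta)(1+g'/\beta^*)}=0.$$

For $k=n$ this is (a). For (b), write $\varphi=\zeta(1+\varphi_m\zeta^m+\cdots)$, do the same for $\psi$, and expand the residues. If $T_\beta=\mu\zeta(1+t_m\zeta^m+\cdots)$, then $\varphi_m=t_m/(1-\mu^m)$. Thus $\varphi_m$, and hence $\psi_m$, is a rational function of the stated kind. ∎

**Proof of Lemma 4.2.** The field $K_{\rm alg}=K\cap\overline{\mathbb Q}$ is a number field, and $K^c\cap\overline{\mathbb Q}=K_{\rm alg}^c$. Hence $\operatorname{Gal}(K^c/K)$ is open in $\widehat{\mathbb Z}^\times$. In particular, it contains the factor $\mathbb Z_p^\times$ for every large $p$.

(a) The conjugates of a primitive $n$-th root correspond to a coset of a subgroup of bounded index in $(\mathbb Z/n)^\times$. Each fixed nontrivial Weyl sum over this coset is an average of Gauss sums, so it is $O(\sqrt n)$. The conjugates therefore equidistribute.

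(b) Take a smooth nonzero $\chi\ge0$ supported in $\mathcal A$. Then
$$\frac1p\sum_{\omega^p=1}\chi(\omega)\chi(\omega^c)=\sum_{j+lc\equiv0\ (p)}\hat\chi(j)\hat\chi(l).$$
This is at least $\hat\chi(0)^2/2$ unless the congruence has a nonzero solution of bounded size. Only boundedly many $c$ admit one.

(c) Suppose first that $\kappa$ is algebraic. Dvornicich and Zannier (2007) prove the following. Let $k$ be a number field, and suppose $G(x^l,y)$ is irreducible in $k^c[x,y]$ for every $l\ge1$, with $\deg_yG\ge1$. Then $G(\omega,y)$ is irreducible over $k^c$ for all but finitely many roots of unity $\omega$.

Since $0<\kappa^2<1$, the roots of $D$ are $x_0$ and $1/x_0$ for some $x_0>1$. Thus $\prod_jD(x^{lc_j})$ is nonconstant and squarefree. The theorem applies to $G=y^2-\prod_jD(x^{c_j})$.

Now suppose $\kappa$ is transcendental. The algebraic closure of $\overline{\mathbb Q}(\kappa)$ in $K\overline{\mathbb Q}$ is a finite extension, with finitely many branch points. For $\omega$ of order greater than $2c_s$, the product is a polynomial in $\kappa$ with simple zeros at
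$$\kappa^2=4/(2+\omega^{c_j}+\omega^{-c_j}).$$
If it is a square, these zeros are branch points. This leaves finitely many $\omega$. ∎

**Proof of Proposition 4.1.** Take $N_1\ge\max(N_0,m)$, to be enlarged in Case 2, and put
$$K=\mathbb Q(i,\kappa,\alpha_k,\alpha'_k:k\le N_1).$$
Choose $p_0$ and $t$ large in terms of $K$, $J$ and $m$. Let $Q=(p_0!)^t$, and let $L$ be generated over $K$ by the resonances of order dividing $Q$. Note that $L$ contains the $Q$-th roots of unity.

We prove by induction on $n>N_1$ that $\alpha_n,\alpha'_n\in L$. An automorphism $\tau\in\operatorname{Aut}(\mathbb C/L)$ takes our pair to one that agrees with it below index $n$ and closes at $\tau\beta$ for every resonance $\beta\in J$. We compare these pairs by Lemma 4.1.

*Case 1: $\kappa\ne0$.* Since $e_n=\beta^{n+2}/\mu$, two solutions of $\mu^n=1$ whose ratio is not a root of unity have different values of $e_n$. Away from $\beta=\beta^*$, closure at both determines $\alpha_n,\alpha'_n$.

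Fix $c_1<\dots<c_4$ such that the corresponding powers of some irrational rotation lie in the interior of $\mu(J)$. For every large $d$ there are then a primitive $d$-th root $\omega$ and points $\beta_1,\dots,\beta_4\in J$ with $\mu(\beta_j)=\omega^{c_j}$. By Lemma 4.2(c), these points generate an extension of $K^c$ of degree 16.

Suppose $n$ has no prime factor above $p_0$. If $n\mid Q$, the two resonances in (A.1) lie in $L$. Otherwise $d=\gcd(n,Q)\ge2^t$, and the points $\beta_1,\beta_2$ just constructed lie in $L$. In either case every $\tau$ fixes $\alpha_n,\alpha'_n$.

Suppose instead that a prime $p>p_0$ divides $n$. Take $d=p$. We claim that no nonempty subproduct $\Pi(\omega)$ of the $D(\omega^{c_j})$ is a square in $L^c$.

Indeed, $L^c$ is generated over $K^c$ by square roots of elements of $K(e^{2\pi i/Q})$. If the claim failed, Kummer theory would make $u\Pi(\omega)$ a square in $K^c$ for some nonzero $u\in K(e^{2\pi i/Q})$. Apply an automorphism of $K^c/K$ that squares $\omega$ and fixes the $Q$-th roots of unity. Then $\Pi(\omega)\Pi(\omega^2)$ is a square in $K^c$. Its factor with the largest exponent occurs once, so this contradicts Lemma 4.2(c). The required size of $p_0$ depends on $K$ and $J$, and not on $L$.

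It follows that
$$\alpha_n,\alpha'_n\in L^c(\beta_1,\beta_2)\cap L^c(\beta_3,\beta_4)=L^c.$$
The same argument shows that $D(\omega)$ is not a square in $L^c$ for any primitive $p$-th root $\omega$. Its two preimages under $\mu$ are therefore conjugate over $L^c$. Their ratio $\beta^2/\omega$ is not a root of unity. If $\omega\in\mu(J)$, our pair closes to order $n$ at both.

Consequently $\tau$ fixes $\alpha_n,\alpha'_n$ whenever it sends a primitive $p$-th root in $\mu(J)$ into $\mu(J)$. Because $L$ is multiquadratic over $K(e^{2\pi i/Q})$, the image of $\operatorname{Aut}(\mathbb C/L)$ in the cyclic group $(\mathbb Z/p)^\times$ has index at most two. By Lemma 4.2(b), every automorphism is a product of two with the property just described. This completes the induction in Case 1.

*Case 2: $\kappa=0$.* Now $\beta^*=-1/\beta$, $\mu=-\beta^2$ and $e_k=-\beta^k$. Let $2^v$ be the largest power of two dividing $m$. Put $k=n$ if $2^{v+1}\nmid n$, and $k=n+m$ otherwise. In both cases $2^{v+1}\nmid k$.

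Choose roots of unity $\eta_\pm$ of order dividing $2^{v+1}$ with $\eta_\pm^k=\pm1$. For an odd divisor $d$ of $k$, consider
$$\mathcal R_\pm=\{i\eta_\pm\omega:\omega^d=1\}.$$
On these sets $\mu^k=1$ and $e_k=\mp i^k$.

There is $C_0$, independent of $n$, such that common closure at $C_0$ points of each set forces $\delta_n=\delta'_n=0$. For $k=n$ this is Lemma 4.1(a). For $k=n+m$, Lemma 4.1(b) gives, for each sign, a rational function of bounded degree with too many zeros. Both functions vanish identically. Adding and subtracting gives
$$U_n\delta_n\equiv\delta_k,\qquad U'_n\delta'_n\equiv\delta'_k.$$
Since $\alpha_m\alpha'_m\ne0$, each of $U_n,U'_n$ is constant for at most one $n$. We take $N_1$ beyond these values, so $\delta_n=\delta'_n=0$.

We also take $N_1$ so large that $d\ge N_1/2^v$ puts $C_0$ points of each $\mathcal R_\pm$ in $J$.

If $k$ has no prime factor above $p_0$, let $d$ be the odd part of $\gcd(k,Q)$. Then $d\ge\min(N_1/2^v,3^t)$ and $\mathcal R_\pm\subset L$, so every $\tau$ fixes $\alpha_n,\alpha'_n$.

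Otherwise take $d=p>p_0$, a prime factor of $k$. Here $L/K$ is cyclotomic and $\operatorname{Aut}(\mathbb C/L)$ maps onto $(\mathbb Z/p)^\times$. Apply Lemma 4.2(b) to the two arcs $(i\eta_\pm)^{-1}J$. It shows that $\tau$ fixes $\alpha_n,\alpha'_n$ unless its image lies in a set of bounded size. Every automorphism is a product of two that avoid this set. This completes the induction in Case 2.

*Conclusion.* All coefficients lie in the finitely generated field $L$, so closure is preserved by $L$-conjugation. Every resonance of large order has an $L$-conjugate in $J$. For $\kappa=0$, apply Lemma 4.2(a) to $\beta$. For $\kappa\ne0$, apply it to $\mu(\beta)$, and use Lemma 4.2(c) to pass between the two preimages. ∎

**Proof of Proposition 5.1.** Suppose $f,g\ne0$, and write $T=T_\beta$. Since $\mu$ is not a root of unity in $\mathbb C(\beta)$, there is a unique series $\varphi=\zeta+\cdots$ over that field with $\varphi\circ T=\mu\varphi$. The series $\psi=\beta^{-1}\varphi\circ\Gamma_\beta^{-1}$ linearizes $\tilde T=\Gamma_{\beta^*}\circ\Gamma_\beta^{-1}$. Set
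$$h=\varphi\circ A_\beta^{-1}=\beta\,\psi\circ B_\beta^{-1},\qquad V=h/h'=\sum_kV_ku^k.$$
For $x\in\mathbb P^1$, use the absolute value $|\cdot|_x=e^{-\operatorname{ord}_x}$. Call a series *integral* at $x$ if all its coefficients have absolute value at most one. At finite $x$, both $A_\beta$ and its inverse are integral.

*Step 1: places where $\beta$ and $\beta^*$ are units.* Here $T$ is integral. If $x$ is not a resonance, the divisors $\mu^j-1$ are units, so $\varphi$ and $V$ are integral.

Let $x$ be a resonance of order $q$, and let $\mathcal C$ be composition with $T^q$. On every finite truncation of the ring of series, $\mathcal C-1$ is nilpotent modulo $\beta-x$. Thus $\log\mathcal C$ converges and is integral. Since $\mathcal C\varphi^j=\mu^{qj}\varphi^j$,
$$(\log\mathcal C)\zeta=\log(\mu^q)\,\varphi/\varphi'.$$
The factor $\log(\mu^q)$ has a simple zero at $x$, because $\mu$ has no critical point on the unit circle. Since $V=(A_\beta'\varphi/\varphi')\circ A_\beta^{-1}$, every $V_k$ has at most a simple pole.

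If the pair closes at $x$, then $\mathcal C\equiv1$ modulo $\beta-x$, and the pole disappears. Hence $V$ is integral at all but finitely many places.

*Step 2: the remaining places.* These are $0,\infty,\kappa,1/\kappa$, with coincidences when $\kappa=0$. The series $\Gamma_\beta^{-1}$ is integral when $|\beta|_x\le1$, and $\Gamma_\beta$ is integral when $|\beta|_x\ge1$.

At each remaining place, $|\mu|_x\ne1$ and the number one lies weakly between $|\beta|_x$ and $|\beta^*|_x$. So either $T,\tilde T$ or their inverses are integral, with multiplier of absolute value less than one.

If $S$ is an integral series with such a multiplier $s\ne0$, its iterates tend to zero geometrically on every closed disc of radius less than one. Also $S^{j+1}/(sS^j)=1+O(S^j/s)$. Therefore $S^j/s^j$ converges on the open unit disc to the linearizing series. Thus $\varphi$ and $\psi$ converge on that disc.

At the finite places it follows that $h$ converges for $|u|_x<1$. At infinity, $B_\beta/\beta$ has an integral inverse, so the second formula for $h$ gives convergence for $|u|_\infty<|\beta|_\infty=e$.

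*Step 3: $V$ is rational.* Let $H_n=\det(V_{j+l})_{0\le j,l<n}$. Suppose $h$ converges for $|u|_x<R$, and take $\rho<R$. By Weierstrass preparation for $h'$, there is a polynomial $\Pi$ with $\Pi(0)=1$ such that the coefficients of $\Pi V$ are $O(\rho^{-k})$.

Row operations replace all but the first $\deg\Pi$ rows by coefficients of $\Pi V$. The remaining entries grow at most exponentially. Hence
$$\log|H_n|_x\le-n^2\log\rho+O(n).$$

Thus infinity contributes at most $-n^2+o(n^2)$ to $\sum_x\log|H_n|_x$. The other places of Step 2 contribute at most $o(n^2)$. The finitely many exceptional resonances contribute at most $O(n)$, and all other terms are nonpositive. The product formula forces $H_n=0$ for all large $n$. By Kronecker's theorem, $V$ is a rational function of $u$ over $\mathbb C(\beta)$.

*Step 4: $V$ has infinitely many zeros.* Work at $x=0$. The reduction of $\Gamma_\beta^{-1}$ is $g$. The reduction of $\Gamma_{\beta^*}$ is invertible if $\kappa\ne0$, and is $f$ if $\kappa=0$. So the reduction of $T$ is nonzero and vanishes to order at least two.

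By Weierstrass preparation, $T$ maps the open unit disc in an algebraic closure of $\mathbb C((\beta))$ onto itself with degree at least two. Since $T'(0)\ne0$, it has a zero $\zeta_1\ne0$. Choose $\zeta_{j+1}$ with $T(\zeta_{j+1})=\zeta_j$.

These points are distinct, and $\varphi$ vanishes at each of them. The points $A_\beta(\zeta_j)$ are therefore distinct zeros of $h$, and hence of $V=h/h'$. But $V=u+\cdots$ is a nonzero rational function, a contradiction. ∎
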